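# The low Mach number limit with no-slip boundary conditions, large temperature variations and ill-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the full compressible Navier–Stokes equations in a smooth bounded domain of $\mathbb R^3$, with the no-slip condition and large temperature variations. We prove that strong solutions exist on a time interval independent of the Mach number for large *ill-prepared* data and every heat conductivity. We identify the limit system, which in general contains an acoustic force. This force vanishes, and the velocity converges strongly, if the limiting data are prepared or the limiting initial temperature is generic.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary, and put $D=\partial_t+u\cdot\nabla$. We study
$$
\begin{gathered}
D\rho+\rho\operatorname{div}u=0,\qquad \rho Du+\varepsilon^{-2}\nabla p=Lu,\\
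c_v\rho D\theta+p\operatorname{div}u=\kappa\Delta\theta+\varepsilon^2\Phi,\qquad p=\rho\theta=1+\varepsilon q,\\
u=0,\quad \partial_n\theta=0\quad\text{on }\partial\Omega .
\end{gathered}\tag{1.1}
$$
Here $L=\mu\Delta+\nu\nabla\operatorname{div}$ with $\nu=\mu+\lambda$, and $\Phi=\frac\mu2|\nabla u+\nabla u^{\mathsf T}|^2+\lambda(\operatorname{div}u)^2$. We assume only $\mu,\kappa,c_v>0$ and $2\mu+3\lambda\ge0$, so that $\nu>0$. Set
$$c_p=c_v+1,\qquad \gamma=c_p/c_v,\qquad k=\kappa/c_p .$$

We write $\|\cdot\|_r$ for the norm of $L^r(\Omega)$, $L^rB=L^r(0,T;B)$ and $CB=C([0,T];B)$. The Leray projection is $\mathbb P$. A *strong solution* has $\rho,\theta>0$ and
$$\rho\in CH^2\cap C^1H^1,\qquad (u,\theta)\in CH^2\cap L^2H^3,\qquad (u_t,\theta_t)\in CL^2\cap L^2H^1 .$$

### Known results

The best previous result for (1.1) is due to Gu, Jiang, Ju and Ou [10], who take $c_v=1$. They prove a uniform lifespan and convergence under these hypotheses:

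* The data are well prepared: $(u_t,q_t)(0)$ is bounded in $L^2$.
* $(q_0,u_0,\theta_0)$ is bounded in $H^2\times H^2\times H^3$, with further bounds on first and weighted second time derivatives at $t=0$.
* $\kappa<4\mu+2\lambda$, and $\Omega$ is simply connected.

Uniform estimates for ill-prepared data are known without boundary (Alazard [1]) and under slip conditions. For the latter, see Masmoudi–Rousset–Sun [15] and Ou–Wang [18] for isentropic flows, and Sun [19] for large temperature variations.

Under the no-slip condition, ill-prepared *weak* isentropic solutions were treated by Desjardins–Grenier–Lions–Masmoudi [6]. Masmoudi–Sun–Wang–Zhang [16] treat ill-prepared strong isentropic solutions with anisotropic viscosity, in a joint limit with vanishing vertical viscosity. To my knowledge, no uniform lifespan was known for general ill-prepared data in a general no-slip domain, even for isentropic flows.

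### New results

Consider data with $u_0=0$ and $\partial_n\theta_0=0$ on $\partial\Omega$, and
$$
\|(q_0,u_0)\|_{H^1}+\varepsilon\|(q_0,u_0)\|_{H^2}+\|\theta_0\|_{W^{2,6}}\le M_0,\qquad \theta_0\ge M_0^{-1}.\tag{1.2}
$$
The initial density is $\rho_0=(1+\varepsilon q_0)/\theta_0$. Define
$$
\begin{aligned}
N(T)={}&\|(u,\operatorname{div}u,\varepsilon u_t,\varepsilon q_t)\|_{L^\infty L^2}+\|q\|_{L^\infty H^1}+\|(\varepsilon u,\varepsilon q,\theta)\|_{L^\infty H^2}+\|u\|_{L^6L^6}\\
&+\|(u,\operatorname{div}u,\varepsilon u_t,\varepsilon q_t,\theta_t)\|_{L^2H^1}+\|q\|_{L^2H^2}+\|(\varepsilon u,\theta)\|_{L^2H^3}.
\end{aligned}
$$

**Theorem 1 (uniform existence).** For every $M_0$ there are $T,\varepsilon_0,C>0$, depending only on $M_0,\Omega,\mu,\lambda,\kappa,c_v$, with the following property. For $0<\varepsilon\le\varepsilon_0$ and all data as above, (1.1) has a unique strong solution on $[0,T]$, and
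$$N(T)\le C,\qquad C^{-1}\le\rho,\theta\le C .$$

We say that a positive function $\theta$ *satisfies (S)* if, for every $\Lambda>0$, the problem
$$-\operatorname{div}(\theta\nabla\varphi)=\Lambda\varphi\ \text{ in }\Omega,\qquad \nabla\varphi=0\ \text{ on }\partial\Omega$$
has no nonzero solution in $H^2$. For constant $\theta$ this is the Schiffer-type condition of [6].

**Theorem 2 (the limit).** Take solutions from Theorem 1 with $\varepsilon\to0$. Along a subsequence, $(q_0,u_0,\theta_0)\rightharpoonup(\bar q_0,\bar u_0,\bar\theta_0)$ in $H^1\times H^1\times W^{2,6}$, and
$$
(\rho,\theta)\to(\bar\rho,\bar\theta)\text{ in }CH^s\ (s<2),\qquad u\rightharpoonup\bar u\text{ in }L^2H^1_0\cap L^6L^6,\qquad |u-\bar u|^2\rightharpoonup e\text{ in }L^3L^3 .
$$
We have $\bar\rho\bar\theta=1$, $\bar u\in CL^2$ and, in distributions,
$$
\begin{gathered}
\bar\rho(\bar\theta_t+\bar u\cdot\nabla\bar\theta)=k\Delta\bar\theta=\operatorname{div}\bar u,\\
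(\bar\rho\bar u)_t+\operatorname{div}(\bar\rho\bar u\otimes\bar u)+\nabla\pi=L\bar u-\tfrac12e\nabla\bar\rho .
\end{gathered}\tag{1.3}
$$
Moreover $\partial_n\bar\theta=0$ on $\partial\Omega$, $\bar\theta(0)=\bar\theta_0$, and $\mathbb P(\bar\rho\bar u)(0)=\mathbb P(\bar u_0/\bar\theta_0)$.

In each of the following cases $e=0$, so that (1.3) is the classical low Mach number system.

**(a)** $\nabla\bar q_0=0$ and $\operatorname{div}\bar u_0=k\Delta\bar\theta_0$. Then $u\to\bar u$ in $CL^2\cap L^2H^1$.

**(b)** $\bar\theta_0$ satisfies (S), with $\bar q_0,\bar u_0$ arbitrary. Then $u\to\bar u$ in $C([t_0,T];L^2)\cap L^2(t_0,T;H^1)$ for every $t_0>0$.

**Theorem 3 (genericity).** For every $\Omega$, condition (S) holds on a dense $G_\delta$ subset of
$$\mathcal T=\{\theta\in W^{2,6}:\ \min\theta>0,\ \partial_n\theta|_{\partial\Omega}=0\}.$$

The data of [10] satisfy (1.2) and (a). Thus we remove well-preparedness, the restriction on $\kappa$ and simple connectivity, and we lower the regularity of the data. The norm $N$ is weaker than the norm in [10]. This is unavoidable, since $u_t(0)$ may have size $\varepsilon^{-1}$. We do not claim to extend their stronger bounds for well-prepared data. Remark 3.2 gives the isentropic version of Theorem 1, and Remark 4.1 shows that strong convergence can fail outside (a) and (b).

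### Method

Acoustic waves are expected to create a boundary layer of width $\sqrt\varepsilon$ and amplitude one. We therefore use no uniform bound on $\nabla u$ beyond $L^2L^2$. There are three main ingredients:

1. We recover the Serrin norm $\|u\|_{L^6L^6}$ from $\operatorname{div}u$ by duality, as in the theory of very weak solutions [7].
2. We split $\theta$ into a Lipschitz part and a part of size $\varepsilon$. This closes an energy estimate for $(\varepsilon u_t,p_t,\Delta\theta)$, whose dissipation is positive for every $\kappa$.
3. We estimate $q$ in $H^2$ through a transported quantity that behaves like the pressure at frequencies below $1/\varepsilon$ and like the density above.

## 2. Tools

We use standard elliptic regularity for the Neumann, Lamé and Stokes problems, the Aubin–Lions–Simon lemma, and Nečas' inequality $\|a\|_2\le C(\|\nabla a\|_{H^{-1}}+\|a\|_{H^{-1}})$; see [8, 9]. We also use Gagliardo–Nirenberg inequalities, including $L^\infty L^2\cap L^2H^1\subset L^4L^3$ and
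$$
\begin{gathered}
\|a\|_\infty\le C\|a\|_{H^1}^{1/2}\|a\|_{H^2}^{1/2},\qquad \|a\|_\infty\le C\|a\|_2^{1/4}\|a\|_{H^2}^{3/4},\\
\|\nabla a\|_4^2\le C\|a\|_6\|a\|_{W^{2,3}},\qquad \|\nabla a\|_4^2\le C\|a\|_\infty\|a\|_{H^2}.
\end{gathered}\tag{2.1}
$$
Three further classical results are needed. Throughout, $T\le1$.

**(T1) Local existence.** Fix $\varepsilon$. Data $(\rho_0,u_0,\theta_0)\in H^2$ that satisfy the boundary conditions and $\min\rho_0,\min\theta_0>0$ generate a unique strong solution. Its lifespan is bounded below in terms of these norms and minima.

This is the $H^2$ theory of [22, Theorem 2.5]. The iteration is the same for the Neumann condition (compare [21, Remark 3.3]). Given $(u,\theta)$ in a ball of the solution class, one solves the continuity equation and then two linear parabolic problems. Their right sides are bounded in $L^4H^1$, with time derivatives bounded in $L^2L^{3/2}$. For small $T$ the ball is therefore preserved, and the map contracts in $L^\infty L^2\cap L^2H^1$.

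**(T2) Stokes problem with variable density** (Danchin [4, §3]). Let $\rho$ be bounded below by a positive constant and bounded in $L^\infty W^{1,6}\cap C^{1/4}([0,T];L^\infty)$. Then
$$\rho\phi_t-\mu\Delta\phi+\nabla\pi=F,\qquad \operatorname{div}\phi=0,\qquad \phi|_{\partial\Omega}=0,\qquad \phi(0)=0$$
has a solution with
$$\|\phi_t\|_{L^{6/5}L^{6/5}}+\|\phi\|_{L^{6/5}W^{2,6/5}}+\|\pi\|_{L^{6/5}W^{1,6/5}}\le K\|F\|_{L^{6/5}L^{6/5}} .$$
Here $K$ depends only on $\Omega$, $\mu$ and the stated bounds on $\rho$.

**(T3) Parabolic regularity** [5, 13]. Let $a$ be positive and continuous on $[0,T]\times\overline\Omega$. The problem $z_t-a\Delta z=F$, $\partial_nz=0$, $z(0)=0$ has a unique solution with
$$\|z_t\|_{L^6L^6}+\|z\|_{L^6W^{2,6}}+T^{-1/15}\|\nabla z\|_{L^\infty L^\infty}\le K\|F\|_{L^6L^6}.$$
Here $K$ depends only on $\Omega$, the upper and lower bounds of $a$, and its modulus of continuity. The last term comes from the parabolic Sobolev embedding, since $6>5$. Solvability persists if a bounded drift is added.

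**Extension and smoothing.** Fix an extension operator $E$ bounded from $H^j(\Omega)$ to $H^j(\mathbb R^3)$ for $0\le j\le3$. Put $(a,b)_j=(Ea,Eb)_{H^j(\mathbb R^3)}$. Let $Ja$ be the restriction to $\Omega$ of the mollification of $Ea$ at scale $\varepsilon$. Then $J$ is uniformly bounded on each $H^j$, and
$$|(a,b)_j|\le C\|a\|_{H^{j-1}}\|b\|_{H^{j+1}}\quad(j=1,2),\tag{2.2}$$
$$\|(J-1)a\|_{H^2}\le C\varepsilon\|a\|_{H^3},\qquad \varepsilon\|Ja\|_{H^2}\le C\|a\|_{H^1}.\tag{2.3}$$

**Lemma 2.1.** There is a linear map $\theta\mapsto b\in H^1_0$, defined for $\theta\in H^2$ with $\partial_n\theta=0$, such that $\operatorname{div}b=k\Delta\theta$ and $\|b\|_{H^j}\le C\|\theta\|_{H^{j+1}}$ for $j=0,1,2$.

*Proof.* Solve $-\Delta b+\nabla\varpi=0$, $\operatorname{div}b=k\Delta\theta$, $b|_{\partial\Omega}=0$. The cases $j=1,2$ are Stokes estimates. For $j=0$, solve $-\Delta\phi+\nabla\pi=b$, $\operatorname{div}\phi=0$, $\phi|_{\partial\Omega}=0$. Since $\int\nabla b:\nabla\phi=0$,
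$$\|b\|_2^2=-k\int\pi\Delta\theta=k\int\nabla\pi\cdot\nabla\theta\le C\|b\|_2\|\nabla\theta\|_2.\qquad\square$$

The field $u-b$ will replace the modified velocity of [1, 12] and its Stokes correction in [10].

The next lemma is a version of the tangential–normal argument of [17, 22]. Choose smooth $\chi_l$ with $\sum\chi_l^2=1$ on $\overline\Omega$. Each is supported either inside $\Omega$ or in a chart of boundary normal coordinates, with $x_3$ the distance to $\partial\Omega$. Let $Z_1,\dots,Z_m$ list the fields $\chi_l\partial_i$, with $i\le3$ in the first case and $i\le2$ in the second. All are tangent to $\partial\Omega$. Put
$$[a,b]=\int\Delta a\,\Delta b+\sum_{i,j}\int Z_iZ_ja\;Z_iZ_jb .$$

**Lemma 2.2.** (i) $\|a\|_{H^2}^2\le C([a,a]+\|a\|_2^2)$.

(ii) If $w\in H^3\cap H^1_0$, $q\in H^2$ and $-Lw+\nabla q=f$, then
$$\|w\|_{H^3}\le C(\|q\|_{H^2}+\|f\|_{H^1}),\qquad [\operatorname{div}w,q]\ge c\|q\|_{H^2}^2-C(\|f\|_{H^1}^2+\|q\|_2^2).$$

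*Proof.* (i) In a boundary chart, $\Delta=\partial_3^2+\sum_{i,j\le2}g^{ij}\partial_i\partial_j$ up to first order terms. Hence $\partial_i\partial_j(\chi_l^2a)$ for $i,j\le2$, and $\partial_3^2(\chi_l^2a)$, are bounded in $L^2$ by $C([a,a]^{1/2}+\|a\|_{H^1})$. The mixed derivatives are bounded by the tangential Fourier transform and the half-line inequality $\|g'\|_2^2\le2\|g\|_2\|g''\|_2$. The interior pieces are immediate. Sum over $l$ and interpolate $\|a\|_{H^1}$.

(ii) Put $S=\|f\|_{H^1}+\|q\|_{H^1}$. Lamé regularity gives the first estimate and $\|w\|_{H^2}\le CS$. Taking the divergence of the equation gives $(\mu+\nu)\Delta\operatorname{div}w=\Delta q-\operatorname{div}f$. Therefore
$$\int\Delta\operatorname{div}w\;\Delta q\ge c\|\Delta q\|_2^2-CS^2 .$$

Let $Z=Z_iZ_j$ act on Cartesian components. Then $Zw\in H^1_0$. Its commutators with $L$ and $\nabla$ have orders three and two, so
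$$\|-LZw+\nabla Zq\|_{H^{-1}}+\|\operatorname{div}Zw-Z\operatorname{div}w\|_2\le CS .$$
Testing with $Zw$ gives
$$\mu\|\nabla Zw\|_2^2\le\int Zq\;Z\operatorname{div}w+CS(\|\nabla Zw\|_2+\|Zq\|_2).$$
Nečas' inequality gives $\|Zq\|_2\le C(\|\nabla Zw\|_2+S)$. Hence $\int Zq\,Z\operatorname{div}w\ge c\|Zq\|_2^2-CS^2$. Sum these inequalities, apply (i), and interpolate $\|q\|_{H^1}$. $\square$

## 3. Proof of Theorem 1

System (1.1) implies
$$\gamma^{-1}Dp+p\operatorname{div}u=k\Delta\theta+\varepsilon^2\Phi/c_p,\tag{3.1}$$
$$c_p\rho D\theta-Dp=\kappa\Delta\theta+\varepsilon^2\Phi.\tag{3.2}$$
We write $v=\varepsilon u_t$, $P=p_t=\varepsilon q_t$ and $\ell=\log\theta$.

**Proposition 3.1.** There is $C_*$, depending only on $M_0$ and the fixed parameters, with the following property. For each $M$ there is $\tau(M)>0$ such that, if $\varepsilon,T\le\tau(M)$ and a strong solution with data (1.2) has $N(T)\le M$, then $N(T)\le C_*$ and $C_*^{-1}\le\rho,\theta\le C_*$.

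This proves Theorem 1. Indeed, (2.1) gives $\|\varepsilon(q_0,u_0)\|_\infty\le C\varepsilon^{1/2}$. The equations then bound $\|(v,P)(0)\|_2$ uniformly for small $\varepsilon$. So we may assume $N(0+)\le C_*$. Take $M=2C_*$. Since $N$ is continuous, it stays at most $C_*$ up to time $\tau(M)$, for as long as the solution exists. By (T1), the solution exists up to that time.

**Conventions.** Constants $C,c$ are independent of $M,T,\varepsilon$. Constants $K$ may also depend on $M$. The letter $\eta$ denotes any quantity bounded by $K(T+\varepsilon)^\delta$ for some absolute $\delta>0$. We choose $\tau(M)$ so that the finitely many $\eta$'s below are as small as needed. In particular $K\eta$ is again an $\eta$, and $C+\eta\le C$.

### Step 0. Pointwise bounds

Since $\theta_t,p_t$ are bounded in $L^2H^1$, (2.1) shows that $\theta$ and $p$ are $\frac14$-Hölder on $[0,T]\times\overline\Omega$, with norm at most $K$. Using (2.1) again,
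$$
\begin{gathered}
C^{-1}\le\rho,\theta,p\le C,\\
\sup_t\big(\|p-1\|_\infty+\|\nabla p\|_3+\|\varepsilon u\|_\infty+\|\varepsilon^2\Phi\|_2\big)\le K\varepsilon^{1/4}.
\end{gathered}\tag{3.3}
$$
Thus $\rho$ satisfies the hypotheses of (T2) with bounds $K$. Also, multiplication by $p^{\pm1}-1$ has norm at most $\eta$ on $H^1$. Moser's inequality gives $\|\ell\|_{H^j}\le C\|\theta\|_{H^j}$ for $j=2,3$.

### Step 1. The Serrin norm

Let $\|F\|_{L^{6/5}L^{6/5}}=1$. By (T2) with time reversed, solve
$$-\rho\phi_t-\mu\Delta\phi+\nabla\pi=F,\qquad \operatorname{div}\phi=0,\qquad \phi|_{\partial\Omega}=0,\qquad\phi(T)=0.$$
Test the momentum equation, in conservation form, with $\phi$. The gradient terms vanish. Both $u$ and $\phi$ vanish on $\partial\Omega$, so
$$\iint u\cdot F=\int\rho_0u_0\cdot\phi(0)+\iint\rho u\otimes u:\nabla\phi-\iint\pi\operatorname{div}u .$$

We have $\|\phi\|_{L^\infty L^{6/5}}\le KT^{1/6}$. The inequality $\|\nabla\phi\|_{3/2}\le C\|\phi\|_{6/5}^{1/4}\|\phi\|_{W^{2,6/5}}^{3/4}$ then gives $\|\nabla\phi\|_{L^{3/2}L^{3/2}}\le KT^{1/12}$. Finally $W^{1,6/5}\subset L^2$. The three terms are therefore bounded by
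$$KT^{1/6}\|u_0\|_6,\qquad KT^{1/12}\|u\|_{L^6L^6}^2,\qquad KT^{1/6}\|\operatorname{div}u\|_{L^\infty L^2}.$$
Hence $\|u\|_{L^6L^6}\le\eta$. Since $\varepsilon u$ is bounded in $L^4W^{2,3}$, (2.1) yields
$$\varepsilon\|\nabla u\|_{L^4L^4}^2\le C\|u\|_{L^4L^6}\|\varepsilon u\|_{L^4W^{2,3}}\le\eta.\tag{3.4}$$

From now on, $X$ and $Y$ denote nonnegative functions, which may change from line to line, with
$$\|X\|_{L^4L^3}\le K,\qquad \|Y\|_{L^6L^6}\le\eta .$$
The bounds obtained so far give
$$|(q,\nabla q,\operatorname{div}u,\nabla^2\theta,\varepsilon\nabla^2u,v,P,\theta_t,\rho_t)|\le X,\qquad |(u,q,\nabla\theta,\nabla p,\nabla\rho,\varepsilon\nabla u)|\le Y .$$
For $\theta_t$ we used (3.2), in which $u\cdot\nabla\theta$, $u\cdot\nabla p$ and $\varepsilon^2\Phi$ are bounded in $L^6L^3$. The bound on $\rho_t$ follows from $\rho=p/\theta$. By Hölder's inequality,
$$\iint X^3+\|(X,\,XY,\,Y^2,\,Y^3)\|_{L^2L^2}\le\eta.\tag{3.5}$$

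### Step 2. The basic energy

Let $b$ be given by Lemma 2.1, and put $y=u-b$. Then $b$ is bounded by $K$ in $L^\infty H^1\cap L^2H^2$, and $\|b_t\|_{L^2L^2}\le K$. We have
$$
\begin{aligned}
\rho Dy-Ly+\varepsilon^{-1}\nabla q&=G:=Lb-\rho b_t-\rho u\cdot\nabla b,\\
\gamma^{-1}Dq+\varepsilon^{-1}\operatorname{div}y&=-q\operatorname{div}u+\varepsilon\Phi/c_p,
\end{aligned}\tag{3.6}
$$
and $\|G\|_{L^2L^2}\le K$. Write $\mathfrak a(y)=\mu\|\nabla y\|_2^2+\nu\|\operatorname{div}y\|_2^2$. Testing with $(y,q)$ gives
$$
\frac12\frac d{dt}\int\Big(\rho|y|^2+\frac{q^2}\gamma\Big)+\mathfrak a(y)=\int G\cdot y+\Big(\frac1{2\gamma}-1\Big)\int q^2\operatorname{div}u+\frac\varepsilon{c_p}\int\Phi q.\tag{3.7}
$$
By (3.4) and (3.5), the right side has $L^1(0,T)$ norm at most $\eta$. Moreover $\|b\|_{L^2H^1}\le\eta$ and $\|b(t)\|_2\le\|b(0)\|_2+\eta$. Thus
$$\|(u,q)\|_{L^\infty L^2}+\|u\|_{L^2H^1}\le C.\tag{3.8}$$

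### Step 3. Splitting the temperature

We claim that
$$\big\||\nabla u|\,|\nabla\theta|\big\|_{L^2L^2}\le C.\tag{3.9}$$
Put $\sigma=kp^{-1/c_p}$ and $h=\theta(1-p^{-1/c_p})$. By (3.2), the potential temperature $\theta-h$ satisfies
$$\rho D(\theta-h)=\sigma(\Delta\theta+\varepsilon^2\Phi/\kappa).$$
Since $|h|\le C\varepsilon|q|$ and $|\nabla h|\le C\varepsilon(|\nabla q|+|q||\nabla\theta|)$, we have
$$\|h\|_{L^\infty L^6}+\|\nabla h\|_{L^2L^6}\le K\varepsilon.\tag{3.10}$$

Let $\theta^\flat$ solve $\rho D\theta^\flat=\sigma\Delta\theta^\flat$ with $\partial_n\theta^\flat=0$ and $\theta^\flat(0)=\theta_0$. Apply (T3) to $\theta^\flat-\theta_0$, with $a=\sigma/\rho$. The source $a\Delta\theta_0-u\cdot\nabla\theta^\flat$ has $L^6L^6$ norm at most $K(1+\|\nabla\theta^\flat\|_{L^\infty L^\infty})$. For small $T$ the gradient term is absorbed, and
$$\|\nabla\theta^\flat\|_{L^\infty L^\infty}\le C,\qquad \|\theta^\flat\|_{L^6W^{2,6}}\le K .$$

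Put $\theta^\sharp=\theta-\theta^\flat$ and $z=\theta^\sharp-h$. Then
$$\rho Dz=\sigma\Delta(z+h)+\sigma\varepsilon^2\Phi/\kappa,\qquad\partial_n(z+h)=0,\qquad z(0)=-h(0).$$
Test with $z^5$, and use $|\nabla\sigma|\le C|\nabla p|$ and Young's inequality:
$$\frac d{dt}\int\rho z^6+c\|\nabla(z^3)\|_2^2\le C\int\big(z^4|\nabla h|^2+z^6|\nabla p|^2+\varepsilon^2|\Phi||z|^5\big).$$
The second term on the right is at most $K\|z^3\|_2\|z^3\|_{H^1}$. The third is at most $C\|\varepsilon^2\Phi\|_2\|z\|_6^2\|z^3\|_{H^1}$. Therefore
$$\frac d{dt}\int\rho z^6\le K\|z\|_6^6+C\big(\|\nabla h\|_6^2+\|\varepsilon^2\Phi\|_2^2\big)\|z\|_6^4 .$$
Apply Gronwall's lemma to $(\int\rho z^6)^{1/3}$, using (3.4) and (3.10). This gives $\|z\|_{L^\infty L^6}\le K\varepsilon$, hence $\|\theta^\sharp\|_{L^\infty L^6}\le K\varepsilon$.

Since $\|\theta^\sharp\|_{L^4W^{2,3}}\le K$, (2.1) yields $\|\nabla\theta^\sharp\|_{L^4L^4}^2\le K\varepsilon$. Consequently
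$$\iint|\nabla u|^2|\nabla\theta|^2\le C\|\nabla u\|_{L^2L^2}^2+K\varepsilon\|\nabla u\|_{L^4L^4}^2 .$$
Now (3.8) and (3.4) prove (3.9).

### Step 4. The time derivatives

Write (3.2) as
$$\frac{P+\kappa\Delta\theta}p=c_p\ell_t+\mathcal H,\qquad \mathcal H=c_p\,u\cdot\nabla\ell-\frac{u\cdot\nabla p}p-\frac{\varepsilon^2\Phi}p.\tag{3.11}$$
Each of the three terms of $\mathcal H$ is bounded by $Y^2$. The gradient of each is bounded by
$$C|\nabla u||\nabla\theta|+C|\varepsilon u||\nabla^2q|+XY+Y^3,$$
where we used $|\nabla u||\nabla p|=|\varepsilon\nabla u||\nabla q|$. By (3.3), (3.5) and (3.9),
$$\|(u\cdot\nabla\ell,\ u\cdot\nabla p/p,\ \mathcal H)\|_{L^2H^1}\le C.\tag{3.12}$$

Apply $\varepsilon\partial_t$ to the momentum equation, and $\partial_t$ to (3.1):
$$
\begin{aligned}
\rho Dv-Lv+\varepsilon^{-1}\nabla P&=-\rho_t(v+\varepsilon u\cdot\nabla u)-\rho v\cdot\nabla u,\\
\frac{DP}{\gamma p}+\varepsilon^{-1}\operatorname{div}v&=\frac kp\Delta\theta_t+\frac1p\Big(\frac{\varepsilon^2\Phi_t}{c_p}-\frac{v\cdot\nabla q}\gamma-P\operatorname{div}u\Big).
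\end{aligned}
$$
Here $\langle\Delta\theta_t,\varphi\rangle=-\int\nabla\theta_t\cdot\nabla\varphi$ for $\varphi\in H^1$, by the Neumann condition. Test these equations with $v$ and $P$, and add the identity
$$\frac{k\kappa}2\frac d{dt}\int\frac{|\Delta\theta|^2}p=k\Big\langle\Delta\theta_t,\frac{\kappa\Delta\theta}p\Big\rangle-\frac{k\kappa}2\int\frac{P|\Delta\theta|^2}{p^2}.$$
These operations are justified by the Lions–Magenes lemma. Indeed $v\in L^2H^1_0$ and $v_t\in L^2H^{-1}$, while $P,\Delta\theta\in L^2H^1$ have time derivatives in $L^2(H^1)'$.

The singular terms cancel. By (3.11), the two terms containing $\Delta\theta_t$ add up to $-\int\nabla\theta_t\cdot\nabla(\kappa\ell_t+k\mathcal H)$. We obtain
$$
\frac12\frac d{dt}\int\Big(\rho|v|^2+\frac{P^2}{\gamma p}+\frac{k\kappa}p|\Delta\theta|^2\Big)+\mathfrak a(v)+\kappa\int\frac{|\nabla\theta_t|^2}\theta=-k\int\nabla\theta_t\cdot\nabla\mathcal H+\int R,
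$$
where, after integrating $\rho(v\cdot\nabla u)\cdot v$ by parts,
$$
\begin{aligned}
R={}&-\rho_t(v+\varepsilon u\cdot\nabla u)\cdot v+u\cdot\operatorname{div}(\rho v\otimes v)+\frac{P^2}{2\gamma}\Big(\partial_t\frac1p+\operatorname{div}\frac up\Big)\\
&+\frac Pp\Big(\frac{\varepsilon^2\Phi_t}{c_p}-\frac{v\cdot\nabla q}\gamma-P\operatorname{div}u\Big)-\frac{k\kappa P|\Delta\theta|^2}{2p^2}+\frac{\kappa\theta_t\nabla\theta\cdot\nabla\theta_t}{\theta^2}.
\end{aligned}
$$
Since $|\varepsilon^2\Phi_t|\le C|\varepsilon\nabla u||\nabla v|$, inspection of each term gives
$$|R|\le X^3+X^2Y^2+XY(|\nabla v|+|\nabla\theta_t|).$$
Hence $\iint|R|\le\eta$. By (3.12), Young's inequality and Neumann regularity,
$$\|(v,P,\operatorname{div}u)\|_{L^\infty L^2}+\|\theta\|_{L^\infty H^2}+\|(v,\theta_t,\ell_t)\|_{L^2H^1}\le C.\tag{3.13}$$
The bound on $\operatorname{div}u$ here follows from (3.1), (3.3) and $u\cdot\nabla p=\varepsilon u\cdot\nabla q$.

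### Step 5. The divergence

Put
$$A=\|\operatorname{div}u\|_{L^2H^1},\qquad B=\|\varepsilon q\|_{L^\infty H^2}+\|q\|_{L^2H^2}.$$
The continuity equation reads $\operatorname{div}u=D\ell-Dp/p$. Together with (3.11)–(3.13) and the multiplier bound of Step 0, it gives
$$\|P+\operatorname{div}u\|_{L^2H^1}+\|P+\kappa\Delta\theta\|_{L^2H^1}\le C.\tag{3.14}$$
In particular,
$$\|P\|_{L^2H^1}+\|\theta\|_{L^2H^3}\le C(1+A).\tag{3.15}$$

Let $d=\operatorname{div}u$. Since $P=\varepsilon q_t$ and $\varepsilon d_t=\operatorname{div}v$, integration by parts in time gives
$$\int_0^T(d,d)_1=\int_0^T(d,d+P)_1-(d,\varepsilon q)_1\Big|_0^T+\int_0^T(\operatorname{div}v,q)_1 .$$
By (2.2), (3.13) and (3.14),
$$A^2\le C(A+B).\tag{3.16}$$

### Step 6. The pressure

Put $w=\varepsilon u$ and $F=\varepsilon u\cdot\nabla u$. Then
$$-Lw+\nabla q=f:=-\rho(v+F).\tag{3.17}$$
We have $|F|\le Y^2$ and $|\nabla F|\le\varepsilon|\nabla u|^2+XY$. So (3.4), (3.5) and (3.13) give
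$$\|F\|_{L^2H^1}\le\eta,\qquad\|f\|_{L^2H^1}\le C .$$
Interpolation between $L^\infty H^2$ and $L^2H^3$ gives $\|w\|_{L^2W^{2,4}}\le KT^{1/8}$.

Define
$$r=\varepsilon^{-1}(\log\rho+J\ell),\qquad\text{so that}\qquad\varepsilon(r-q)=\big(\log p-(p-1)\big)+(J-1)\ell .$$
By (3.3), the first term on the right has $H^2$ norm at most
$$C(\|p-1\|_\infty+\|\nabla p\|_3)\|p-1\|_{H^2}\le\eta\,\varepsilon\|q\|_{H^2}.$$
Hence (2.3), (3.13) and (3.15) give
$$\|\varepsilon(r-q)\|_{L^\infty H^2}\le C,\qquad\|r-q\|_{L^2H^2}\le C(1+A).\tag{3.18}$$

The continuity equation becomes
$$\varepsilon^2Dr+\operatorname{div}w=g:=\varepsilon J\ell_t+w\cdot\nabla J\ell.\tag{3.19}$$
By (2.3) and $W^{2,4}\subset W^{1,\infty}$,
$$\|g\|_{H^2}\le C\big(\|\ell_t\|_{H^1}+\|w\|_\infty\|\ell\|_{H^3}+\|w\|_{W^{2,4}}\|\ell\|_{H^2}\big),$$
so $\|g\|_{L^2H^2}\le C$.

Apply each $\mathcal P\in\{\Delta,Z_iZ_j\}$ to (3.19) and test with $\mathcal Pr$. The commutator satisfies
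$$\|\mathcal P(u\cdot\nabla r)-u\cdot\nabla\mathcal Pr\|_2\le C\|u\|_{W^{2,4}}\|r\|_{H^2}.$$
Thus $\mathcal Pr\in CL^2$ solves a transport equation with source in $L^2L^2$. The velocity lies in $L^2W^{1,\infty}$ and vanishes on $\partial\Omega$, so Friedrichs' lemma justifies the test. We get
$$\frac12\frac d{dt}[\varepsilon r,\varepsilon r]+[\operatorname{div}w,r]\le C\|g\|_{H^2}\|r\|_{H^2}+C\|w\|_{W^{2,4}}\|\varepsilon r\|_{H^2}\|r\|_{H^2}.$$
The time integral of the last term is at most $\eta$. Lemma 2.2(ii), applied to (3.17), gives
$$[\operatorname{div}w,r]\ge c\|q\|_{H^2}^2-C\big(\|f\|_{H^1}^2+\|q\|_2^2+\|r-q\|_{H^2}^2\big).$$
Integrate in time and use (1.2), (3.8), (3.18) and Lemma 2.2(i). The result is $B\le C(1+A)$. With (3.16) this gives $A^2\le C(1+A)$. Therefore, by (3.15) and Lemma 2.2(ii),
$$A+B+\|P\|_{L^2H^1}+\|(\theta,w)\|_{L^2H^3}\le C .$$

### Step 7. The remaining norms

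By (2.2), $\frac d{dt}(w,w)_2\le C\|v\|_{H^1}\|w\|_{H^3}$. Hence $\|w\|_{L^\infty H^2}\le C$.

Next, $F_t=v\cdot\nabla u+u\cdot\nabla v$. Test with $F$ and integrate the first term by parts:
$$\frac d{dt}\|F\|_2^2\le C\int\big(|u||v||\nabla F|+|u||F||\nabla v|\big)\le\int\big(XY|\nabla F|+Y^3|\nabla v|\big).$$
Thus $\|F\|_{L^\infty L^2}\le C$, and (3.17) gives $\|\nabla q\|_{L^\infty L^2}\le C$.

Every term of $N(T)$ is now bounded independently of $M$. This proves Proposition 3.1 and Theorem 1. $\square$

**Remark 3.2.** Theorem 1 also holds for the isentropic system $p=\rho^\gamma$, with $\theta$ deleted from (1.2) and $N$. Equation (3.1) then has right side zero. Take $b=0$, omit Step 3, and delete all terms containing $\theta$ or $\Phi$. In Step 5 use $P+\gamma\operatorname{div}u$. In Step 6 use $r=\varepsilon^{-1}\log p$, which solves $\varepsilon^2Dr+\gamma\operatorname{div}w=0$.

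## 4. Proof of Theorem 2

Now $T$ and $M$ are fixed, so all bounds of Section 3 are uniform in $\varepsilon$. We pass to subsequences freely, and $o(1)$ refers to $\varepsilon\to0$.

### 4.1. Compactness

For every $s<2$, the Aubin–Lions–Simon lemma and interpolation give
$$\theta\to\bar\theta\text{ in }CH^s\cap L^2H^{s+1},\qquad(p,\rho)\to(1,1/\bar\theta)\text{ in }CH^s,\qquad b\to\bar b\text{ in }CL^2\cap L^2H^s .$$
Let $\bar u$ be the weak limit of $u$, and put $\bar y=\bar u-\bar b$. Passing to the limit in (3.1) and (3.2) gives the first line of (1.3), with the initial and boundary conditions for $\bar\theta$. In particular $\bar y\in L^2V$, where $V=\{\phi\in H^1_0:\operatorname{div}\phi=0\}$. Also
$$G\rightharpoonup\bar G=L\bar b-\bar\rho\bar b_t-\bar\rho\bar u\cdot\nabla\bar b\quad\text{in }L^2L^2 .$$

Decompose $y=\omega+\xi$, with $\xi=\rho^{-1}\nabla\psi$, where
$$\int\rho^{-1}\nabla\psi\cdot\nabla\varphi=\int y\cdot\nabla\varphi\quad(\varphi\in H^1),\qquad\int\psi=0.\tag{4.1}$$
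Then $\mathbb P\omega=\omega$ and $\xi\cdot n=0$ on $\partial\Omega$. Since $\nabla\rho$ is bounded in $L^\infty L^6$, Neumann regularity gives
$$\|\psi\|_{H^2}+\|\xi\|_{H^1}\le C\|\operatorname{div}\xi\|_2=C\|\operatorname{div}y\|_2\le C.\tag{4.2}$$
Because $\bar y$ is solenoidal, (4.1) shows that $\psi\rightharpoonup0$ and $\xi\rightharpoonup0$. Hence $\omega\rightharpoonup\bar y$ in $L^2H^1$.

The field $\mathbb P(\rho y)$ is bounded in $L^\infty L^2\cap L^2H^1$. By (3.6), its time derivative is bounded in $L^2V'$. So it converges to $\mathbb P(\bar\rho\bar y)$ strongly in $L^2L^2$, and weakly in $L^2$ uniformly in $t$. Therefore
$$\iint\rho|\omega|^2=\iint\mathbb P(\rho y)\cdot\omega\to\iint\bar\rho|\bar y|^2 .$$
Together with the $L^6L^6$ bounds, this yields
$$\omega\to\bar y\quad\text{and}\quad u-\xi\to\bar u\quad\text{in }L^4L^4.\tag{4.3}$$
In particular $|\xi|^2\rightharpoonup e$.

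On $\partial\Omega$ we have $y=\bar y=0$, so $\xi=\bar y-\omega$ there. The trace inequality $\|a\|_{L^2(\partial\Omega)}^2\le C\|a\|_2\|a\|_{H^1}$ now gives
$$\xi\to0\quad\text{in }L^2((0,T)\times\partial\Omega).\tag{4.4}$$

We also have the acoustic equations
$$\varepsilon q_t+\gamma\operatorname{div}\xi\to0,\qquad\varepsilon\nabla\psi_t+\nabla q\to0\qquad\text{in }L^2L^2.\tag{4.5}$$
The first follows from (3.4)–(3.6). For the second, differentiate (4.1) in time and use the momentum equation:
$$\int\rho^{-1}\nabla(\varepsilon\psi_t+q)\cdot\nabla\varphi=\varepsilon\int\big(\rho^{-1}Lu-u\cdot\nabla u-b_t+\rho^{-1}\rho_t\xi\big)\cdot\nabla\varphi .$$
Take $\varphi=\varepsilon\psi_t+q$. Interpolation gives $\varepsilon\|u\|_{L^2H^2}\le C\varepsilon^{1/2}$, and (3.3) gives $\|\varepsilon u\cdot\nabla u\|_{L^2L^2}\le C\varepsilon^{1/4}$. The terms $b_t$ and $\rho_t\xi$ are bounded in $L^2L^2$. This proves (4.5).

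### 4.2. The limit equation

We follow the local method of Lions and Masmoudi [14]. We have
$$\operatorname{div}(\rho\xi\otimes\xi)=(\operatorname{div}\xi)\nabla\psi+\tfrac12\nabla(\rho|\xi|^2)+\tfrac12|\xi|^2\nabla\rho .$$
By (4.5), in distributions,
$$\gamma(\operatorname{div}\xi)\nabla\psi=-\varepsilon(q\nabla\psi)_t-\tfrac12\nabla(q^2)+o(1).$$
Test (3.6) with solenoidal fields and use (4.3). In the limit,
$$(\bar\rho\bar y)_t+\operatorname{div}(\bar\rho\bar u\otimes\bar y)-\mu\Delta\bar y=\bar G-\tfrac12e\nabla\bar\rho\quad\text{in }L^2V',\tag{4.6}$$
where the divergence term means $\partial_j(\bar\rho\bar u_j\bar y)$. This is the second line of (1.3). The initial condition follows from the uniform weak convergence of $\mathbb P(\rho y)$. An acoustic term of this kind was derived formally, in the periodic case, in [3].

We also need the energy equality for (4.6). Reflect evenly at $t=0$ and $t=T$, and let $\bar y_\delta$ be a mollification of $\bar y$ in time. Since $\bar\rho_t\in L^4L^3$ and $\bar y\in L^6L^6$, Friedrichs' lemma gives $(\bar\rho\bar y_\delta)_t\to(\bar\rho\bar y)_t$ in $L^2V'$. Apply
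$$\frac d{dt}\int\bar\rho|a|^2=2\langle(\bar\rho a)_t,a\rangle-\int\bar\rho_t|a|^2$$
first to $a=\bar y_\delta-\bar y_{\delta'}$ and then to $a=\bar y_\delta$. The first choice shows $\bar y\in CL^2$. The second, with the continuity equation, gives
$$\frac12\frac d{dt}\int\bar\rho|\bar y|^2+\mu\|\nabla\bar y\|_2^2=\int\big(\bar G-\tfrac12e\nabla\bar\rho\big)\cdot\bar y.\tag{4.7}$$

### 4.3. Stability of the acoustic energy

In this subsection, time integrals run over $[s,t]\subset[0,T]$, and every $o(1)$ is uniform in $s,t$. For products of a weakly and a strongly convergent factor, this uniformity follows from weak convergence in $L^1$.

Put $\tilde q=q-|\Omega|^{-1}\int q_0$ and
$$\mathcal E=\frac12\int\Big(\rho|y-\bar y|^2+\frac{\tilde q^2}\gamma\Big)=\frac12\int\Big(\rho|\omega-\bar y|^2+\rho|\xi|^2+\frac{\tilde q^2}\gamma\Big).$$
We shall prove
$$\sup_{[s,T]}\mathcal E+\int_s^T\|\nabla(y-\bar y)\|_2^2\le C\,\mathcal E(s)+o(1).\tag{4.8}$$

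Testing the momentum equation with $u$ gives $\iint q\operatorname{div}u=O(\varepsilon)$. Integrating the second equation of (3.6) then gives $\int_\Omega\tilde q=O(\varepsilon)$. So we may replace $q^2$ by $\tilde q^2$ in the time integral of (3.7), up to $o(1)$. The last term of (3.7) contributes $o(1)$, because $\varepsilon\Phi$ is bounded in $L^2L^2$ and tends to zero in $L^1L^1$, while $q$ is bounded in $L^6L^6$.

Furthermore, $\int\rho y\cdot\bar y\to\int\bar\rho|\bar y|^2$ uniformly in time, since $\bar y([0,T])$ is compact in $L^2$. Subtracting (4.7) from (3.7), we obtain
$$
\begin{aligned}
\mathcal E\Big|_s^t&+\int_s^t\big(\mu\|\nabla(y-\bar y)\|_2^2+\nu\|\operatorname{div}\xi\|_2^2\big)\\
&=\iint G\cdot\xi+\Big(\frac1{2\gamma}-1\Big)\iint\tilde q^2\operatorname{div}u+\frac12\iint|\xi|^2\nabla\bar\rho\cdot\bar y+o(1).
\end{aligned}\tag{4.9}
$$

Call a term *admissible* if, for each $\delta>0$, it is at most
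$$\int_s^t\big(\delta\|\operatorname{div}\xi\|_2^2+C_\delta(1+\|\bar y\|_6^2)\,\mathcal E\big)+o(1).$$
By (4.2) and interpolation, $\int\|\xi\|_4^2$ and $\int\|\xi\|_3\|\operatorname{div}\xi\|_2$ are admissible. Next, integrate $\varepsilon\frac d{dt}\int\xi\cdot\nabla q$ in time and use (4.5). This gives
$$\iint\rho^{-1}|\nabla q|^2=\gamma\iint|\operatorname{div}\xi|^2+o(1).\tag{4.10}$$
So $\int\|\tilde q\|_4^2$ is admissible too. We now check each term on the right of (4.9).

1. The last integral is at most $C\int\|\bar y\|_6\|\xi\|_2\|\xi\|_6$, which is admissible by (4.2).

2. Write $\operatorname{div}u=k\Delta\theta+\operatorname{div}\xi$. By (4.5), $\iint\tilde q^2\operatorname{div}\xi=-\frac\varepsilon{3\gamma}\int\tilde q^3\big|_s^t+o(1)=o(1)$. Also $|\iint\tilde q^2\Delta\theta|\le C\int\|\tilde q\|_4^2$.

3. We have $\iint Lb\cdot\xi=o(1)$ after integration by parts. Indeed $\nabla b$ and its boundary trace converge strongly in $L^2$, while $\xi\rightharpoonup0$ in $L^2H^1$.

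4. By (4.3), $-\iint\rho(u\cdot\nabla b)\cdot\xi=-\iint\rho(\xi\cdot\nabla b)\cdot\xi+o(1)\le C\int\|\xi\|_4^2+o(1)$.

5. Since $\int b\cdot\nabla\varphi=k\int\nabla\theta\cdot\nabla\varphi$ for all $\varphi\in H^1$, we have $-\iint\rho b_t\cdot\xi=k\iint\theta_t\Delta\psi$. The temperature equation gives
$$\theta_t=-\xi\cdot\nabla\theta-c_v^{-1}\theta\operatorname{div}\xi+\Gamma,\qquad\Gamma=-(u-\xi)\cdot\nabla\theta+\frac{(\kappa-kp)\Delta\theta+\varepsilon^2\Phi}{c_v\rho}.$$
Here $\Gamma$ converges strongly in $L^2L^2$, and $\Delta\psi=\rho\operatorname{div}\xi+\xi\cdot\nabla\rho\rightharpoonup0$. Hence
$$k\iint\theta_t\Delta\psi\le-\frac k{c_v}\iint p|\operatorname{div}\xi|^2+C\int\big(\|\xi\|_3\|\operatorname{div}\xi\|_2+\|\xi\|_3^2\big)+o(1).$$

All terms are therefore admissible. Choose $\delta$ small compared with $\nu$. Gronwall's lemma gives (4.8).

**Case (a).** Here $\tilde q(0)\to0$ and $y(0)\to\bar u_0-\bar b(0)$ in $L^2$. The latter field lies in $V$. Since $\phi\mapsto\mathbb P(\bar\rho(0)\phi)$ is injective on the range of $\mathbb P$, the initial condition shows that it equals $\bar y(0)$. Thus $\mathcal E(0)\to0$, and (4.8) proves (a).

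### 4.4. Case (b): the acoustic waves die out

By (4.8), it suffices to find times $s_\varepsilon\to0$ with $\mathcal E(s_\varepsilon)\to0$. Put
$$\beta_\varepsilon(t)=\|\omega-\bar y\|_2^2+\|\xi\|_{L^2(\partial\Omega)}^2+\|\varepsilon q_t+\gamma\operatorname{div}\xi\|_2^2+\|\varepsilon\nabla\psi_t+\nabla q\|_2^2,$$
extended by zero outside $[0,T]$. By (4.3)–(4.5), there are $\delta_\varepsilon\to0$ with $\delta_\varepsilon\ge\sqrt\varepsilon$ and $\int\beta_\varepsilon\le\delta_\varepsilon^3$.

By the Hardy–Littlewood inequality, the set where $\beta_\varepsilon$ or its maximal function exceeds $\delta_\varepsilon$ has measure at most $C\delta_\varepsilon^2$. Choose $s_\varepsilon\in(\delta_\varepsilon,2\delta_\varepsilon)$ outside this set. Then
$$\beta_\varepsilon(s_\varepsilon)\to0,\qquad\int_{-R}^R\beta_\varepsilon(s_\varepsilon+\varepsilon\tau)\,d\tau\to0\quad\text{for every }R.$$

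The functions $\tau\mapsto(\psi,\tilde q)(s_\varepsilon+\varepsilon\tau)$ are bounded in $H^2\times H^1$. Their $\tau$-derivatives are bounded in $L^2_{\rm loc}(\mathbb R;H^1\times L^2)$. So they are precompact in $C_{\rm loc}(\mathbb R;H^1\times L^2)$. Any limit $(\Psi,Q)$ is bounded in $H^2\times H^1$ on $\mathbb R$, has zero spatial mean, and satisfies
$$Q_\tau+\gamma\operatorname{div}(\bar\theta_0\nabla\Psi)=0,\qquad\Psi_\tau+Q=0,\qquad\nabla\Psi|_{\partial\Omega}=0 .$$

Expand $\Psi$ in the Neumann eigenspaces of $-\operatorname{div}(\bar\theta_0\nabla\,\cdot)$:
$$\Psi=\sum_{\Lambda>0}\big(\varphi_\Lambda\cos(\sqrt{\gamma\Lambda}\,\tau)+\varphi'_\Lambda\sin(\sqrt{\gamma\Lambda}\,\tau)\big).$$
The series converges in $L^2$, uniformly in $\tau$. Therefore
$$\frac2R\int_0^R\Psi\cos(\sqrt{\gamma\Lambda}\,\tau)\,d\tau\to\varphi_\Lambda\qquad(R\to\infty)$$
in $L^2$, and hence weakly in $H^2$. It follows that $\nabla\varphi_\Lambda=0$ on $\partial\Omega$, so $\varphi_\Lambda=0$ by (S). In the same way $\varphi'_\Lambda=0$.

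Thus $\Psi=Q=0$. Evaluating at $\tau=0$ and using $\beta_\varepsilon(s_\varepsilon)\to0$ gives $\mathcal E(s_\varepsilon)\to0$. This proves Theorem 2. $\square$

**Remark 4.1.** Strong convergence can fail. Let $\Omega$ be a ball, and take fixed radial data that violate (a). Then $y$ is a radial field. Hence $\omega=\bar y=0$, and $\mathfrak a(y)=(\mu+\nu)\|\operatorname{div}y\|_2^2\le C$. By (3.7),
$$\mathcal E(t)\ge\mathcal E(0)-C\sqrt t-o(1),\qquad\liminf\mathcal E(0)>0 .$$
Suppose $u\to\bar u$ in $L^2L^2$. Then $\xi\to0$ in $L^2L^2$, and so does $\operatorname{div}\xi$, because it is bounded in $L^2H^1$. By (4.10), $\mathcal E\to0$ in $L^1(0,T)$, a contradiction.

## 5. Proof of Theorem 3

This is a transversality argument in the spirit of [2, 11, 20]. Write $A_\theta=-\operatorname{div}(\theta\nabla\,\cdot)$ and $\mathcal X=\{\varphi\in H^2:\nabla\varphi|_{\partial\Omega}=0\}$.

Let $\mathcal F_m\subset\mathcal T$ be the set where (S) fails for some $\Lambda\le m$. The corresponding normalized eigenfunctions have mean zero and are bounded in $H^2$, locally uniformly in $\theta$. Hence $\mathcal F_m$ is closed in $\mathcal T$. By Baire's theorem, it suffices to show that $\mathcal F_m$ has empty interior.

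Fix $\theta\in\mathcal F_m$. Let $\Lambda_j$ be the finitely many values in $(0,m]$ for which $E_j=\mathcal X\cap\ker(A_\theta-\Lambda_j)$ is nonzero, and let $d_j=\dim E_j$.

**Test functions.** Since $\theta\in C^{1,1/2}(\overline\Omega)$, Schauder and Fredholm theory for the Dirichlet problem give an infinite-dimensional space of solutions $\zeta\in C^2(\overline\Omega)$ of $A_\theta\zeta=\Lambda_j\zeta$. Choose a subspace $\mathcal Z_j$ of dimension $d_j$ whose elements satisfy these finitely many linear conditions:

* $\zeta$ is orthogonal to the Neumann eigenspace of $\Lambda_j$;
* $\int_\Sigma\theta\,\partial_n\zeta=0$ on each component $\Sigma$ of $\partial\Omega$.

Elements of $\mathcal X$ are constant on each $\Sigma$. Green's formula therefore shows that $\mathcal Z_j$ is orthogonal to $(A_\theta-\Lambda_j)\mathcal X$.

**Claim.** If $0\ne\varphi\in E_j$, $\zeta\in\mathcal Z_j$ and $\nabla\varphi\cdot\nabla\zeta\equiv0$, then $\zeta=0$.

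By Schauder theory, $\varphi\in C^2(\overline\Omega)$. Its constant value on each $\Sigma$ is nonzero. Otherwise its Cauchy data would vanish there, contradicting unique continuation for $|\Delta\varphi|\le C(|\varphi|+|\nabla\varphi|)$. Since $\nabla\varphi=0$ on $\partial\Omega$, we have there
$$\nabla^2\varphi=(\Delta\varphi)\,n\otimes n,\qquad\Delta\varphi=-\Lambda_j\varphi/\theta\ne0 .$$
Taking the normal derivative of $\nabla\varphi\cdot\nabla\zeta=0$ gives $\partial_n\zeta=0$. So $\zeta$ lies in the Neumann eigenspace, and $\zeta=0$. This proves the claim.

**Choice of a direction.** The products $\nabla\varphi\cdot\nabla\zeta$, with $\varphi\in E_j$, $\zeta\in\mathcal Z_j$ and $j$ arbitrary, span a finite-dimensional space. Choose a finite-dimensional $W\subset C_c^\infty(\Omega)$ such that no nonzero element of this span is orthogonal to $W$. Define $B_j(\varphi,h)\in\mathcal Z_j^*$ by
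$$B_j(\varphi,h)\zeta=\int h\,\nabla\varphi\cdot\nabla\zeta .$$
By the claim, $B_j(\varphi,\cdot):W\to\mathcal Z_j^*$ is onto for each $\varphi\ne0$. Hence
$$\{(\varphi,h)\in E_j\times W:\ \|\varphi\|_2=1,\ B_j(\varphi,h)=0\}$$
is a manifold of dimension $(d_j-1)+\dim W-d_j=\dim W-1$. Its projection to $W$ has measure zero. Choose $h\in W$ outside these finitely many projections.

**Conclusion.** Suppose $\theta+s_ih\in\mathcal F_m$ with $0\ne s_i\to0$. Let $\varphi_i\in\mathcal X$ be normalized eigenfunctions with eigenvalues $\Lambda^{(i)}\le m$. Along a subsequence, for some $j$, we have $\Lambda^{(i)}\to\Lambda_j$ and $\varphi_i\to\varphi\in E_j$ in $H^1$, with $\|\varphi\|_2=1$. Now
$$(A_\theta-\Lambda_j)\varphi_i=(\Lambda^{(i)}-\Lambda_j)\varphi_i+s_i\operatorname{div}(h\nabla\varphi_i).$$
Testing with $\varphi$ gives $\Lambda^{(i)}-\Lambda_j=O(s_i)$. Test next with $\zeta\in\mathcal Z_j$, divide by $s_i$, and use $\int\varphi_i\zeta\to\int\varphi\zeta=0$. In the limit $B_j(\varphi,h)=0$, contradicting the choice of $h$.

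So $\theta+sh\notin\mathcal F_m$ for all small $s\ne0$, and $\mathcal F_m$ has empty interior. $\square$
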